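\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\theoremstyle{remark}
\newtheorem{rmk}{Remark}[section]
\newcommand{\eps}{\epsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Ss}{\mathbb S}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\cF}{\mathcal F}
\newcommand{\cM}{\mathcal M}
\newcommand{\cT}{\mathcal T}
\newcommand{\cB}{\mathcal B}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\sa}{\mathsf a}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\step}[1]{\medskip\noindent\underline{Step #1.}}

\begin{document}

\title{Validity of Half-Space Equations for the Periodic Lorentz Gas}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In neutron transport, the boundary value of the limiting diffusion equation is the end-state of a half-space problem. We derive this rule from deterministic mechanics, for the planar periodic Lorentz gas at fixed scatterer density in curved domains. With finite horizon, the half-space Liouville equation has an end-state in every irrational direction. These end-states are the Dirichlet data of the interior equation whenever almost every normal to the boundary is irrational, and in the disk the convergence has an algebraic rate. For isotropic data we also find the first-order correction, with an extrapolation length given by a Green--Kubo formula. With infinite horizon the rule holds in every smooth domain, and the end-state is an explicit average of the incoming data over the corridor directions.
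\end{abstract}

\maketitle

\section{Introduction}

Particles that enter a strongly scattering medium lose their initial directions within a few mean free paths, and further inside their density solves a diffusion equation. Transport theory has a rule for the boundary condition of this equation \cite{BLP,BSS}. One solves a half-space problem at each boundary point and takes its limit at infinity, the end-state, as the Dirichlet datum. At the next order the boundary is displaced by Milne's extrapolation length. On curved boundaries this is delicate. Wu and Guo \cite{WG} showed that the flat half-space solution is not a uniform approximation in the disk. Li, Lu and Sun \cite{LLS} proved that its end-state is still the correct datum, with an interior error $O(\eps^{2/3})$. Non-convex domains are treated in $L^2$ in \cite{GW}, and polygons in \cite{OW}.

These works start from a kinetic equation, in which scattering is random by assumption. In this paper we show that the rule follows from Newton's equations in the standard deterministic model of diffusion. Let $Q\subset\R^2$ be the complement of a nonempty, locally finite, $\Z^2$-periodic family of disjoint compact convex scatterers, with $C^3$ boundaries of positive curvature. The billiard flow $\Phi_tz=(y_t,\omega_t)$ on $\overline Q\times\Ss^1$ has unit speed and preserves the measure
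\[
 \dd z=\frac{\dd y\dd\omega}{2\pi|Q\cap[0,1]^2|},
\]
which is a probability measure on $\cM=(\overline Q/\Z^2)\times\Ss^1$. The horizon is called finite if the free flights have bounded length, and infinite otherwise. Let $\Omega$ be a bounded smooth domain with outward normal $n$. We study the steady Liouville equation
\begin{equation}\label{eq:main}
\begin{gathered}
 \omega\cdot\nabla_xF^\eps=0\quad\text{in }(\Omega\cap\eps Q)\times\Ss^1,\qquad\text{with specular reflection on }\eps\partial Q,\\
 F^\eps=h(x,\omega)\quad\text{for }x\in\partial\Omega,\ \omega\cdot n(x)<0,
\end{gathered}
\end{equation}
and its half-space equation
\begin{equation}\label{eq:half}
\begin{gathered}
 \omega\cdot\nabla_yf_{n,s}=0\quad\text{in }(Q\cap\{y\cdot n<s\})\times\Ss^1,\qquad\text{with specular reflection on }\partial Q,\\
 f_{n,s}=h(\omega)\quad\text{for }y\cdot n=s,\ \omega\cdot n<0.
\end{gathered}
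\end{equation}
In both problems the solution is the value of $h$ at the first point where the backward trajectory meets the boundary. We extend it by zero outside the domain. The values of $h$ are transported without being averaged, so limits have to be taken against test functions. We use test functions on the scale of a single cell:
\[
 \langle F^\eps,\psi\rangle_k=\int F^\eps(\eps(k+y),\omega)\,\psi(y,\omega)\dd z,\qquad k\in\Z^2.
\]

Suppose first that the horizon is finite. Then the diffusion matrix
\begin{equation}\label{eq:D}
 D=\lim_{T\to\infty}\frac1{2T}\int_\cM(y_T-y_0)\otimes(y_T-y_0)\dd z
\end{equation}
exists and is positive definite \cite{BS,CM}. Call $n\in\Ss^1$ irrational if it is not parallel to a lattice vector. Our first result is that, for irrational $n$, the solution of \eqref{eq:half} converges weakly as $s\to\infty$ to the constant $\int h(-\omega)\dd\pi_n$, where $\pi_n$ is a probability measure on $\cM$ (Theorem~\ref{thm:half}). If almost every normal to $\partial\Omega$ is irrational, then $\langle F^\eps,\psi\rangle_k\to u(x)\int\psi\dd z$ as $\eps k\to x\in\Omega$, where
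\begin{equation}\label{eq:limit}
 \nabla\cdot(D\nabla u)=0\quad\text{in }\Omega,\qquad u(x)=\bar h(x):=\int h(x,-\omega)\dd\pi_{n(x)}\quad\text{on }\partial\Omega
\end{equation}
(Theorem~\ref{thm:valid}). No convexity is needed. In the disk the interior error is $O(\eps^\gamma)$ for some $\gamma>0$, which is the mechanical counterpart of the estimate in \cite{LLS}.

Our second result concerns the next order (Theorem~\ref{thm:first}). Fick's law holds cell by cell. If $h=g(x)$, the density is $u+\eps u_1+o(\eps)$, where $u_1$ solves the same interior equation and
\begin{equation}\label{eq:ell}
 u_1=-\ell(n)\cdot\nabla u\quad\text{on }\partial\Omega,\qquad
 \ell(n)=\lim_{T\to\infty}\int_0^T\Bigl(1-\frac tT\Bigr)\int\omega_t\dd\pi_n\dd t .
\end{equation}
Thus the extrapolation length is the mean further displacement that an escaping particle would make if the scatterers continued beyond the boundary.

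Our third result treats infinite horizon (Theorem~\ref{thm:inf}). Now particles leave along the finitely many directions $e$ of the corridors, the strips free of scatterers. With explicit geometric weights $a_e$, the limit is \eqref{eq:limit} with $D$ replaced by $A=\sum_ea_e\,e\otimes e$ and with
\begin{equation}\label{eq:hinf}
 \bar h(x)=\frac{\sum_ea_e\,(e\cdot n(x))_+^2\,h(x,-e)}{\sum_ea_e\,(e\cdot n(x))_+^2}.
\end{equation}
No condition on the normals is required, and the current has size $\eps|\log\eps|$.

Fourier's and Fick's laws for the random Lorentz gas in a slab were obtained in low density limits \cite{LS,BNPP}. At fixed density the closest works are those of Dolgopyat and N\'andori \cite{DN} and of N\'andori and Teolis \cite{NT}. The former proves that a semi-infinite Lorentz tube has a limiting density and that a long tube has a linear profile. The latter formulates the problem for planar domains and proves local equilibrium in rectangles. Both also treat the evolution in time, which we do not. They assume finite horizon and flat boundaries aligned with the lattice. A curved boundary has no periodicity, and to our knowledge none of \eqref{eq:limit}, \eqref{eq:ell}, \eqref{eq:hinf} was known for one. Irrational normals play a similar role in elliptic homogenization \cite{GVM}, and a first-order correction to harmonic measure for a rotation invariant random walk is found in \cite{JK}.

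Our main tool is an exact coding of trajectories by independent words. It combines the towers of Young and Chernov \cite{Y,C} with the regeneration construction of Zweim\"uller \cite{Zw} and Korepanov \cite{K}. The visited cells then follow a random walk, but the exit state is a discontinuous function of the whole past and future of the code. We control this dependence by a bound on grazing trajectories that is uniform in the size of the domain. The end-state is then produced by a conservation law, analogous to the conservation of the second angular moment used in \cite{LLS}.

Section~\ref{sec:walk} constructs the coding. Sections~\ref{sec:half}, \ref{sec:valid} and \ref{sec:first} assume finite horizon and deal in turn with the half-space equation, the interior limit and the first-order terms. Section~\ref{sec:inf} deals with infinite horizon.

\section{Comparison with a Random Walk}\label{sec:walk}

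Give the label $0$ to one scatterer in each $\Z^2$-orbit, and the label $k$ to its translate by $k$. Fix $b\ge1$ such that each scatterer lies in the open disk of radius $b$ about its label. Let $\cT$ be the collision map on outgoing states, $\mu$ its invariant probability measure modulo $\Z^2$, and $\kappa$ the change of label during a flight. Flight lengths are bounded below. The function $\kappa$ is integrable, and $\mu(\kappa)=0$ by time reversal.

We use the towers of \cite{Y} for finite horizon and of \cite{C} for infinite horizon. We state their properties in terms of two-sided itineraries of the return map to the base. There are a countable alphabet $\mathcal A$, an ergodic probability measure $\nu$ on $\mathcal A^\Z$ invariant under the shift $\sigma$, a return time $R=R(\sa_0)\ge1$, a measurable map $\sa\mapsto z(\sa)$ into the collision states with label $0$, and $\theta\in(0,1)$, such that the following hold on an invariant set of full measure.
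\begin{itemize}
\item[(Y1)] The scatterers on which $\cT^iz(\sa)$, $0\le i\le R$, lie depend only on $\sa_0$, and $\cT^Rz(\sa)=X(\sa_0)+z(\sigma\sa)$ with $X(\sa_0)\in\Z^2$. Moreover $\nu(e^{cR})<\infty$ for some $c>0$, and $\mu(f)=\nu\bigl(\sum_{i<R}f(\cT^iz)\bigr)/\nu(R)$.
\item[(Y2)] If $\sa_j=\sa'_j$ for $|j|\le m$, then $|\cT^iz(\sa)-\cT^iz(\sa')|\le C\theta^m$ for $0\le i\le R$.
\item[(Y3)] Let $p(\sa_0|\mathsf x)$ be the conditional probability of $\sa_0$ given $\mathsf x=(\sa_1,\sa_2,\dots)$. Then $\log p(\sa_0|\cdot)$ is $C_0$-Lipschitz for the metric $\theta^{s(\mathsf x,\mathsf x')}$, where $s$ is the length of the common initial segment.
\item[(Y4)] If the horizon is finite, the values of $X$ generate $\Z^2$.
\end{itemize}
The last property follows from the minimality theorem of Sz\'asz and Varj\'u \cite{SV1}: on the tower, $\kappa$ is not cohomologous to a function with values in a coset of a proper subgroup. Indeed, $\kappa$ is cohomologous to the function equal to $X$ on the top level and to $0$ elsewhere.

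The next statement is a two-sided form of the construction in \cite{Zw,K}. We include its short proof.

\begin{thm}\label{thm:code}
There are a countable set $W$ and a measure $\PP$ on $W^\Z$ with independent, identically distributed coordinates such that {\rm(Y1), (Y2)} and {\rm(Y4)} hold with $(W^\Z,\PP)$ in place of $(\mathcal A^\Z,\nu)$.
\end{thm}

\begin{proof}
Let $\nu^+$ be the law of $(\sa_j)_{j\ge0}$, and choose $L$ with $L':=\theta L+C_0<L$. Suppose a sequence has density $f$ with respect to $\nu^+$, where $\log f$ is $L$-Lipschitz. Given its first letter $\sa_0$, the rest has a density $f_1$ proportional to $f(\sa_0\mathsf x)p(\sa_0|\mathsf x)$. Hence $\log f_1$ is $L'$-Lipschitz and $f_1\ge e^{-L'}$. For a fixed small $q>0$ we can write $f_1=q+(1-q)f_2$, where $\log f_2$ has Lipschitz constant at most $L'/(1-qe^{L'})\le L$.

We may therefore sample $\nu^+$ letter by letter, starting from $f=1$. After each letter we toss an independent coin, and continue with density $1$ with probability $q$, and with density $f_2$ otherwise. The returns to density $1$ cut the sequence into independent, identically distributed words. Let $W$ be the set of finite words, and $\PP$ the two-sided product of their law. Extend $R$ and $X$ additively to words. Given the earlier letters and coins, the law of a letter is at most $e^L$ times its $\nu$-law. So the conditional mean of $e^{cR}$ for one letter is at most $(1-q)^{-1/2}$ when $c$ is small, and $\E e^{cR(w_0)}<\infty$.

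Concatenate $w\in W^\Z$ into $\sa(w)$, with $w_0$ starting at index $0$. The probability measure $\E\sum_{i<|w_0|}\delta_{\sigma^i\sa(w)}/\E|w_0|$ is shift invariant, and its one-sided marginal is absolutely continuous with respect to $\nu^+$. By ergodicity it equals $\nu$. Thus $z(w):=z(\sa(w))$ is defined almost surely and satisfies (Y1) and (Y2). Each letter is itself a word of positive probability, which gives (Y4).
\end{proof}

\noindent{\it Notation.} Under $\PP_k$ we follow the trajectory starting at $k+z(w)$. Set
\[
 S_j=k+X(w_0)+\dots+X(w_{j-1}),\qquad \cF_j=\sigma(w_i:i<j).
\]
By (Y1), $S_j$ is a centered random walk. The $R(w_j)$ flights starting at $S_j+z(\sigma^jw)$ form the $j$th \emph{arc}. Let $r(w)$ be the duration of arc $0$, let $\bar r=\E r$, and put
\[
 \rho(w_0)=b+\sum_{i<R}\bigl(|\kappa(\cT^iz)|+2b\bigr),\qquad\rho_j=\rho(w_j).
\]
Then $r+b\le\rho$, and both arc $j$ and $S_{j+1}$ lie in $B(S_j,\rho_j)$. Since the flow is the suspension of $\cT$, (Y1) gives
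\begin{equation}\label{eq:unfold}
 \int_{Q\times\Ss^1}\psi\dd z=\frac1{\bar r}\sum_{l\in\Z^2}\E\Psi_l,\qquad\Psi_l(w)=\int_0^{r(w)}\psi(l+\Phi_tz(w))\dd t .
\end{equation}

A domain $G$ is \emph{admissible} if it is a half-plane, or $\Omega/\eps$ with $\eps$ small. Its signed distance function $d$ is positive inside. In the second case $|\nabla^2d|\le C\eps$ on $\{|d|\le c/\eps\}$. We write $\tau$ for the first exit time from $G$, $Z=(y_\tau,\omega_\tau)$ for the exit state, and $J$ for the index of the arc containing it. Functions of $Z$ are set to zero for starting points outside $G$. Let
\[
 N=\min\{j:d(S_j)\le-b\}.
\]
If $d(k)\ge b$, then $J<N$. A nonconstant centered walk on the line oscillates, so in all cases considered below $N$ is almost surely finite, and by \eqref{eq:unfold} the solutions of \eqref{eq:main} and \eqref{eq:half} are defined almost everywhere. Constants $c,C$ do not depend on $G$, $\eps$ or $k$. A check denotes reversal of the velocity, as in $\check\psi(y,\omega)=\psi(y,-\omega)$. By time reversal,
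\begin{equation}\label{eq:reverse}
 \langle F^\eps,\psi\rangle_k=\int\check\psi(z-k)\,\check h(\eps y_\tau,\omega_\tau)\dd z .
\end{equation}

The exit state is unstable when a trajectory is nearly tangent to $\partial G$ or collides near it. For small $a>0$ define
\[
 \cB_a=\bigl\{(y,\omega):|d(y)|\le a,\ \min\bigl(|\omega\cdot\nabla d(y)|,\operatorname{dist}(y,\partial Q)\bigr)\le a\bigr\}.
\]

\begin{lem}\label{lem:graze}
{\rm(a)} For every $j$, $k$ and unit square, the $\PP_k$-probability that arc $j$ meets $\cB_a$ over this square is at most $Ca^{1/2}$.

\noindent{\rm(b)} Let a trajectory start at a collision in $G$ and avoid $\cB_a$ until the end of the flight in which it leaves $G$. Let the corresponding collision points of a second trajectory be within $\eta<a/2$ of those of the first. Let $G'=\{d'>0\}$ be admissible, with $|d'-d|\le\eta$ along these flights of the second trajectory. Then the second trajectory first leaves $G'$ during the corresponding flight, and the two exit states differ by at most $C\eta/a$.
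\end{lem}

\begin{proof}
(a) Let $\phi$ be the restriction of $d$ to the boundary of a scatterer near $\partial G$, parametrized by arc length. The curvature is bounded below and $\nabla^2d$ is small, so $|\phi''|\ge c$ wherever $|\phi'|\le1/2$. Since $\phi''$ is bounded, the curve splits into boundedly many intervals on each of which $|\phi'|\ge1/4$ or $|\phi''|\ge c$. Hence $|\{|\phi|\le4a\}|\le Ca^{1/2}$, and the part of $\cB_{2a}$ over a square of side $2$ has measure at most $C(a^2+a^{3/2})$. An arc that meets $\cB_a$ spends a time at least $a$ in $\cB_{2a}$ near that point. By \eqref{eq:unfold}, the expected number of lattice translates of arc $0$ that meet $\cB_a$ over the given square is at most $Ca^{1/2}$. Arc $j$ is a lattice translate of a curve with the same law as arc $0$.

(b) A maximal time interval on which the first trajectory has $|d|\le a$ contains no collision, and on it $d$ crosses $[-a,a]$ monotonically with speed greater than $a$. Initially $d>a$, so the first such interval is a downward crossing and contains $\tau$. Match corresponding flights affinely. Then $d'$ on the second trajectory differs from $d$ on the first by at most $2\eta$. Its first zero therefore occurs in the part of this crossing where $|d|\le2\eta$, which has length at most $4\eta/a$. The directions of the two flights differ by at most $C\eta$.
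\end{proof}

The last lemma of this section passes from $\PP_k$ to arbitrary initial densities.

\begin{lem}\label{lem:dens}
Let $G_i$ be admissible, let $k_i\in\Z^2$ satisfy $d_i(k_i)\to\infty$, and let $f_i$ be uniformly bounded. Suppose that $\E_{k_i+l}[f_i(Z)|\cF_0]$ converges in probability to the same constant $f_*$ for each $l\in\Z^2$. Then $\int\psi(z-k_i)f_i(Z)\dd z\to f_*\int\psi\dd z$ for every $\psi\in L^1$.
\end{lem}

\begin{proof}
The exit state is constant along an arc contained in $G_i$. By \eqref{eq:unfold} and dominated convergence, the integral is $\bar r^{-1}\sum_l\E_{k_i+l}[\Psi_lf_i(Z)]+o(1)$. For fixed $m$, the hypothesis applied to each value of $S_m-k_i$ shows that $\E_{k_i+l}[f_i(Z)|\cF_m]\to f_*$ in probability. It remains to approximate $\Psi_l$ in $L^1$ by $\E[\Psi_l|\cF_m]$.
\end{proof}

\section{End-States of the Half-Space Equation}\label{sec:half}

In this section and the next two the horizon is finite. Then $\rho\le CR$ has an exponential moment, and $\Sigma=\E[X\otimes X]$ is positive definite by (Y4). The norm $\|f\|_{\rm Lip}$ includes the supremum norm. We allow the data in \eqref{eq:half} to depend periodically on $y$.

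\begin{thm}\label{thm:half}
There are probability measures $\pi_n$ on $\cM$, $n\in\Ss^1$, such that
\begin{equation}\label{eq:holder}
 |\pi_n(f)-\pi_{n'}(f)|\le C\|f\|_{\rm Lip}|n-n'|^{1/20},
\end{equation}
and such that for every irrational $n$, every $h\in C(\cM)$ and every $\psi\in L^1$, the solution of \eqref{eq:half} satisfies
\[
 \lim_{s\to\infty}\int f_{n,s}\,\psi\dd z=\pi_n(\check h)\int\psi\dd z .
\]
\end{thm}

\begin{rmk}
The position $y_t$ depends continuously on the initial state, also through grazing collisions \cite[Chapter 2]{CM}. So for each $T$ the set where $y_{-t}\cdot n\le y_0\cdot n$ for $0\le t\le T$ is closed. It contains all exit states with $\tau\ge T$, and hence carries $\pi_n$. Its Liouville measure tends to zero as $T\to\infty$. Thus $\pi_n$ is singular with respect to the flux measure $(\omega\cdot n)_+\dd z$. In particular, the bound of the end-state by the incoming flux in \cite[Lemma 2.2]{LLS} fails for data in $C(\cM)$.
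\end{rmk}

We prepare the proof with five lemmas. The first three hold in every admissible domain, for $d(k)\ge b$.

\begin{lem}\label{lem:occ}
For $s,t\ge0$,
\begin{gather}
 \E_k\#\{j<N:d(S_j)\le s\}\le C(1+s)^2,\label{eq:occ}\\
 \PP_k\bigl(\rho_j>t+d(S_j)_+^{1/2}\text{ for some }j<N\bigr)\le Ce^{-ct}.\label{eq:jump}
\end{gather}
Moreover $\E_k|d(S_N)|\le C$, and $\E_kN\le C\eps^{-2}$ if $G=\Omega/\eps$.
\end{lem}

\begin{proof}
It suffices to prove \eqref{eq:occ} for large $s\le\sup d$. Within distance $Cs$ of any point with $-b<d\le s$, the set $\{d\le-b\}$ contains a disk of radius $cs$. By the central limit theorem, the walk is in this disk $\lfloor s^2\rfloor$ steps later with probability at least $c$. The visits can therefore be grouped into blocks of $\lfloor s^2\rfloor$ steps, each of which is the last with conditional probability at least $c$. This gives \eqref{eq:occ} and the bound on $\E_kN$.

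Since $\rho_j$ is independent of $\cF_j$, the probability in \eqref{eq:jump} is at most $C\sum_{s\ge0}(1+s)^2e^{-c(t+\sqrt s)}$. Outside that event, $\rho_j\ge d(S_j)$ implies $d(S_j)\le2t+1$ and $\rho_j\le2t+1$. Taking $j=N-1$ gives $|d(S_N)|\le b+2t+1$.
\end{proof}

For a function $f$ on $\overline Q\times\Ss^1$ with $\|f\|_{\rm Lip}\le1$, set $V(k)=\E_kf(Z)$ if $d(k)\ge b$, and $V(k)=0$ otherwise.

\begin{lem}\label{lem:forget}
We have
\begin{gather}
 \PP_k(\text{some arc }j<N\text{ meets }\cB_a)\le Ca^{1/4},\label{eq:graze}\\
 \bigl|\E_k[f(Z)|\cF_0]-V(k)\bigr|\le Ce^{-cd(k)}\quad\text{almost surely}.\label{eq:forget}
\end{gather}
\end{lem}

\begin{proof}
Let $m$ be the integer part of a large constant times $|\log a|$. For $j\ge m$, keep $S_{j-m}$ fixed and replace the words of index less than $j-m$ by independent copies. By (Y2) this moves arc $j$ by at most $a$, in position and in direction. Given $\cF_{j-m}$, the new arc has the law of arc $m$ under $\PP_{S_{j-m}}$. The probability in \eqref{eq:graze} is thus at most
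\[
 \sum_{j<m}p_j(k)+\E_k\sum_{i<N}p_m(S_i),\qquad p_j(l)=\PP_l(\text{arc }j\text{ meets }\cB_{3a}).
\]
For $t\ge m^2$ we have $\PP(\rho_0+\dots+\rho_m\ge t)\le e^{-ct}$. With Lemma~\ref{lem:graze}(a) this gives $p_j(l)\le Cm^4a^{1/2}$ for $j\le m$, and also $p_m(l)\le Ce^{-cd(l)}$ when $d(l)>m^2+1$. By \eqref{eq:occ} the total is at most $Cm^8a^{1/2}\le Ca^{1/4}$.

For \eqref{eq:forget} we may assume that $d(k)$ is large. Let $w'$ have the same words as $w$ for $j\ge0$ and an independent past. Now take $m=\lfloor c_1d(k)\rfloor$ with $c_1$ small. Except with probability $Ce^{-cd(k)}$ we have $\rho_0+\dots+\rho_m<d(k)$, so neither trajectory exits before arc $m$. From that arc on, their collision points are within $\eta=C\theta^m$. Apply \eqref{eq:graze} to $w'$ with $a=\eta^{1/2}$, and then Lemma~\ref{lem:graze}(b). The exit states differ by at most $C\eta^{1/2}$ outside an event of probability $Ce^{-cd(k)}$. This event and the exit state of $w'$ are independent of $\cF_0$.
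\end{proof}

Conditioning on $\cF_1$ and using \eqref{eq:forget}, we obtain
\begin{equation}\label{eq:harm}
 \E V(k+X)-V(k)=O(e^{-cd(k)}).
\end{equation}
For functions on $\Z^2$, the symbol $\nabla$ denotes forward differences.

\begin{lem}\label{lem:grad}
If $d(k)$ is large, then $|\nabla V(k)|\le Cd(k)^{-1}$ and $|\nabla^2V(k)|\le Cd(k)^{-2}$.
\end{lem}

\begin{proof}
Let $L=d(k)/2$, and let $U$ be $V$ or one of its differences of a fixed order. Then $U$ is bounded, and \eqref{eq:harm} gives
\[
 \E\bigl(U(l+X)-U(l)\bigr)^2=\E U(l+X)^2-U(l)^2+O(e^{-cL}),\qquad l\in B(k,L).
\]
Fix $0<t<t'<1$. Multiply by $\zeta((l-k)/L)$, where $\zeta\ge0$ is smooth, compactly supported in $B(0,t')$, and equal to $1$ near $\overline{B(0,t)}$. Sum over $l$ and move the translation by $X$ onto $\zeta$. Since $\E X=0$ and $X$ has exponential tails, the right side is at most $CL^{-2}\sum_{B(k,t'L)}U^2+Ce^{-cL}$. Finitely many values of $X$ generate $\Z^2$, so
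\[
 \sum_{B(k,tL)}|\nabla U|^2\le CL^{-2}\sum_{B(k,t'L)}U^2+Ce^{-cL}.
\]
By iteration, $L^i\nabla^iV$ has bounded mean square on $B(k,L/2)$ for $i\le4$. The discrete Sobolev inequality completes the proof.
\end{proof}

\begin{lem}\label{lem:comp}
Let $G$ be a half-plane and $s=d(k)\ge b$. Let $G'$ be admissible, with $d'(k)\ge b$ and $|d-d'|\le\eta$ on $B(k,t)$, where $1\le t\le\infty$. Outside an event of $\PP_k$-probability $C(\eta^{1/8}+st^{-1/3})$, the exits from $G$ and $G'$ both occur in $B(k,t)$, and the exit states differ by at most $C\eta^{1/2}$.
\end{lem}

\begin{proof}
Suppose $t<\infty$. The martingale $d(S_{j\wedge N})$ is bounded below by the integrable variable $d(S_N)$. By Lemma~\ref{lem:occ} it exceeds $L\ge1$ with probability at most $Cs/L$. By \eqref{eq:occ}, the sum of $\rho_j$ over the $j<N$ with $d(S_j)\le L$ has mean at most $CL^2$. So the arcs $j<N$ stay in $B(k,t)$ except with probability $C(s/L+L^2/t)$, and we take $L=t^{1/3}$. For all $t\le\infty$ we conclude by \eqref{eq:graze} and Lemma~\ref{lem:graze}(b) with $a=\eta^{1/2}$.
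\end{proof}

Now let $f$ be periodic. For $G=\{y\cdot n<s\}$ write $M_f(n,s)=V(0)$, so that $V(l)=M_f(n,s-l\cdot n)$. Define
\[
 p_n(t)=\frac2{n\cdot\Sigma n}\bigl(\E(t-X\cdot n)_+-t_+\bigr),\qquad t\in\R .
\]
Since $\E X=0$, this is a probability density. It satisfies $p_n(t)\le Ce^{-c|t|}$ and $\|p_n-p_{n'}\|_{L^1}\le C|n-n'|$. The next lemma is our conservation law.

\begin{lem}\label{lem:cons}
For each $n\in\Ss^1$ there is a probability measure $\pi_n$ on $\cM$ such that
\[
 \int p_n(t)M_f(n,s-t)\dd t=\pi_n(f)+O(e^{-cs})\qquad\text{for }s\ge0,\ \|f\|_{\rm Lip}\le1 .
\]
\end{lem}

\begin{proof}
The left side is a bounded function of $s$. Its second derivative in the sense of distributions is $2(n\cdot\Sigma n)^{-1}(\E M_f(n,s-X\cdot n)-M_f(n,s))$, which is $O(e^{-cs})$ by \eqref{eq:harm}. Its first derivative therefore has a limit, and boundedness forces this limit to be zero. Integrating twice shows that the function converges exponentially. The limit is linear and positive in $f$, and equals $1$ for $f=1$. Hence it is given by a probability measure on the compact space $\cM$.
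\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:half}]
Let $\|f\|_{\rm Lip}\le1$. Lemma~\ref{lem:comp}, with $t=\infty$ and with $t=1+|n-n'|^{-1/2}$, gives for $s,s'\ge b$
\begin{equation}\label{eq:Mreg}
 |M_f(n,s)-M_f(n,s')|\le C|s-s'|^{1/8},\qquad|M_f(n,s)-M_f(n',s)|\le Cs|n-n'|^{1/16}.
\end{equation}
By Lemma~\ref{lem:cons}, $|\pi_n(f)-\pi_{n'}(f)|\le C(e^{-cs}+s|n-n'|^{1/16})$ for every $s\ge b$. A logarithmic choice of $s$ proves \eqref{eq:holder}.

Next put
\[
 \delta_n(q)=\max_{|t|\le1}\ \min_{l\in\Z^2,\,|l|\le q}|t-l\cdot n| .
\]
This is continuous in $n$, and decreases to zero as $q\to\infty$ if $n$ is irrational. For large $s$ and $|t|\le\sqrt s$ there is $l\in\Z^2$ with $|l|\le3\sqrt s$ and $|t-l\cdot n|\le\delta_n(\sqrt s)$. Lemma~\ref{lem:grad} gives $M_f(n,s-l\cdot n)-M_f(n,s)=V(l)-V(0)=O(s^{-1/2})$, and \eqref{eq:Mreg} compares $M_f(n,s-l\cdot n)$ with $M_f(n,s-t)$. Averaging against $p_n(t)$ yields
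\begin{equation}\label{eq:Mrate}
 |M_f(n,s)-\pi_n(f)|\le C\bigl(s^{-1/2}+\delta_n(\sqrt s)^{1/8}\bigr).
\end{equation}
For Lipschitz $h$ the theorem follows from \eqref{eq:Mrate}, \eqref{eq:forget} and Lemma~\ref{lem:dens}, since $\int f_{n,s}\psi\dd z=\int\check h(Z)\check\psi\dd z$. Continuous $h$ are handled by uniform approximation.
\end{proof}

\section{Validity in Curved Domains}\label{sec:valid}

From here to the end of Section~\ref{sec:first} we assume that
\begin{equation}\label{eq:H}
 n(x)\text{ is irrational for almost every }x\in\partial\Omega .
\end{equation}
This holds for all strictly convex domains and for all domains with analytic boundary. We allow incoming data $h(x,x/\eps,\omega)$ with $h\in C(\partial\Omega\times\cM)$, and let $u$ solve \eqref{eq:limit} with $\bar h(x)=\pi_{n(x)}(\check h(x,\cdot))$. This datum is continuous by \eqref{eq:holder}. By a \emph{test function} we mean a compactly supported Lipschitz function on $\R^2\times\Ss^1$.

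\begin{thm}\label{thm:valid}
If $\eps\to0$ and $\eps k\to x\in\Omega$, then $\langle F^\eps,\psi\rangle_k\to u(x)\int\psi\dd z$ for every $\psi\in L^1$. If moreover $h$ is Lipschitz, $\psi$ is a test function and the curvature of $\partial\Omega$ does not vanish, then
\[
 \Bigl|\langle F^\eps,\psi\rangle_k-u(\eps k)\int\psi\dd z\Bigr|\le C\eps^\gamma
\]
uniformly for $\eps k$ in a compact subset of $\Omega$. Here $\gamma>0$ is an absolute constant.
\end{thm}

\begin{rmk}
We have not tried to optimize $\gamma$. For this class of data, \eqref{eq:H} cannot be dropped. If $\partial\Omega$ has a flat piece in $\{x_2=1\}$ and $\phi$ is supported there, the datum $\phi(x)\cos(2\pi y_2)$ equals $\phi(x)\cos(2\pi/\eps)$, and the solution oscillates with $\eps$.
\end{rmk}

We first note that $D=\Sigma/(2\bar r)$. Indeed, by \eqref{eq:unfold}, $y_T-y_0=S_{j(T)}-S_0+O(\rho_0+\rho_{j(T)})$, where $j(T)$ is the index of the arc at time $T$. Here $j(T)\le CT+1$, and $j(T)/T\to1/\bar r$ by the ergodic theorem. The claim follows from Donsker's theorem, which persists under an absolutely continuous change of measure, and from the moment bounds
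\begin{equation}\label{eq:max}
 \Bigl\|\max_{j\le CT}\bigl(|S_j-S_0|+\rho_j\bigr)\Bigr\|_{L^p}\le C_p\sqrt T,\qquad T\ge1,\ p<\infty .
\end{equation}

Let $\Lambda_x$ be the harmonic measure of $\nabla\cdot D\nabla$ in $\Omega$. Its density is bounded when $x$ stays in a compact subset. Let $G=\Omega/\eps$. For $f\in C(\partial\Omega\times\cM)$ set
\[
 V(k)=\E_kf(\eps y_\tau,Z),\qquad\bar f(x)=\pi_{n(x)}(f(x,\cdot)).
\]
A Lipschitz $f$ will be extended to a bounded Lipschitz function on $\R^2\times\cM$. The lemmas of Section~\ref{sec:half} then apply to $V$.

\begin{lem}\label{lem:exit}
If $\eps k\to x\in\Omega$, then $V(k)\to\Lambda_x(\bar f)$. If $f$ is Lipschitz and the curvature of $\partial\Omega$ does not vanish, then $V(k)=\Lambda_{\eps k}(\bar f)+O(\eps^\gamma)$ on compact subsets.
\end{lem}

\begin{proof}
By approximation we may assume that $f$ is Lipschitz. Let $K$ be large with $K\le\eps^{-1/16}$, let $N_K=\min\{j:d(S_j)\le K\}$, and let $x_K$ be a point of $\partial\Omega$ nearest to $\eps S_{N_K}$.

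\step1 By \eqref{eq:jump}, except with probability $Ce^{-cK}$ we have $\rho_j<d(S_j)/2$ for all $j<N_K$. On this $\cF_{N_K}$-measurable event there is no exit before arc $N_K$, and $d(S_{N_K})\ge K/2$. So \eqref{eq:forget} gives $V(k)=\E_kV(S_{N_K})+O(e^{-cK})$.

Suppose $K/2\le d(l)\le K$, and let $x'\in\partial\Omega$ be nearest to $\eps l$. On $B(l,\eps^{-1/4})$ the function $d(y)$ differs from $d(l)-n(x')\cdot(y-l)$ by $O(\eps^{1/2})$. Lemma~\ref{lem:comp} yields $V(l)=M_{f(x',\cdot)}(n(x'),d(l))+O(K\eps^{1/16})$. With \eqref{eq:Mrate} and $q=\sqrt{K/2}$ we find
\begin{equation}\label{eq:match}
 |V(k)-\E_k\bar f(x_K)|\le C\bigl(K^{-1/2}+K\eps^{1/16}+\E_k\,\delta_{n(x_K)}(q)^{1/8}\bigr).
\end{equation}

\step2 We claim that
\begin{equation}\label{eq:hm}
 |\E_k\phi(x_K)-\Lambda_{\eps k}(\phi)|\le C\|\phi\|_{C^{1/20}(\partial\Omega)}(\eps K)^{1/100}.
\end{equation}
Normalize the norm to $1$, and mollify $\phi$ at scale $\eta$, at the cost $C\eta^{1/20}$. The solution $v$ of $\nabla\cdot D\nabla v=0$ with the mollified datum extends to $\R^2$ with $\|v\|_{C^3}\le C\eta^{-4}$. Since $\Sigma$ is a multiple of $D$, we have $\E v(\eps(l+X))-v(\eps l)=O(\eps^3\eta^{-4})$ for $l\in G$. Lemma~\ref{lem:occ} gives $\E_kN_K\le C\eps^{-2}$ and $\E_k|d(S_{N_K})|\le CK$. Hence $\E_kv(x_K)=v(\eps k)+O(\eps K\eta^{-4})$, and we take $\eta=(\eps K)^{1/5}$.

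In particular, for fixed $K$ the law of $x_K$ tends to $\Lambda_x$. Let $\eps\to0$ and then $K\to\infty$ in \eqref{eq:match}. The first assertion follows from \eqref{eq:H} and dominated convergence.

\step3 By Dirichlet's approximation theorem there is $l\in\Z^2$ with $0<|l|\le C_1q^{1/4}$ and $|l\cdot n|\le q^{-1/4}$. If $|l\cdot n|\ge2C_1q^{-3/4}$, the multiples of $l$ show that $\delta_n(q)\le q^{-1/4}$. The remaining directions $n$ are covered by $Cq^{1/2}$ intervals of length $Cq^{-3/4}$. When the curvature does not vanish, the same is true of the corresponding boundary points. Their indicator function has a majorant with Lipschitz norm $Cq^{3/4}$ and integral $Cq^{-1/4}$. By \eqref{eq:hm},
\[
 \E_k\,\delta_{n(x_K)}(q)^{1/8}\le C\bigl(q^{-1/32}+q^{3/4}(\eps K)^{1/100}\bigr).
\]
We can also apply \eqref{eq:hm} to $\bar f$, by \eqref{eq:holder}. With $K=\eps^{-1/100}$ every error is a positive power of $\eps$.
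\end{proof}

For a test function $\psi$, the variable $\Psi_l$ in \eqref{eq:unfold} vanishes unless $\rho_0\ge|l|-C$. By (Y2),
\begin{equation}\label{eq:Psi}
 \|\Psi_l\|_{L^2}+\theta^{-m}\bigl\|\Psi_l-\E[\Psi_l|\cF_m]\bigr\|_{L^2}\le Ce^{-c|l|}.
\end{equation}
Thus $|\E[\Psi_lX(w_m)]|\le C\theta^me^{-c|l|}$, and the limit
\[
 \chi_0(\psi)=\lim_{m\to\infty}\frac1{\bar r}\sum_l\E_l[\Psi_lS_m]\in\R^2
\]
is reached exponentially fast.

\begin{lem}\label{lem:cell}
If $f$ is Lipschitz and $\psi$ is a test function, then uniformly for $\eps k$ in a compact subset of $\Omega$,
\[
 \int\psi(z-k)f(\eps y_\tau,Z)\dd z=V(k)\int\psi\dd z+\chi_0(\psi)\cdot\nabla V(k)+O(\eps^{3/2}).
\]
\end{lem}

\begin{proof}
Let $m=\lfloor\eps^{-1/2}\rfloor$. The following replacements cause errors smaller than any power of $\eps$. By \eqref{eq:unfold}, replace the integral by $\bar r^{-1}\sum_l\E_{k+l}[\Psi_lf(\eps y_\tau,Z)]$. By \eqref{eq:Psi}, replace $f(\eps y_\tau,Z)$ by its conditional expectation given $\cF_m$. By \eqref{eq:forget} and the exponential moment of $\rho$, replace that by $V(S_m)$. Lemma~\ref{lem:grad} and the boundedness of $V$ give
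\[
 V(S_m)=V(k)+(S_m-k)\cdot\nabla V(k)+O(\eps^2|S_m-k|^2).
\]
The last term contributes $O(\eps^2m)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:valid}]
Use \eqref{eq:reverse} and take $f=\check h$. For Lipschitz $h$, the convergence follows from Lemma~\ref{lem:exit}, \eqref{eq:forget} and Lemma~\ref{lem:dens}. It extends to continuous $h$ because $|F^\eps|\le\sup|h|$. The rate follows from Lemmas~\ref{lem:exit}, \ref{lem:cell} and \ref{lem:grad}.
\end{proof}

\section{Fick's Law and the Extrapolation Length}\label{sec:first}

We now identify the terms of order $\eps$. For a test function $\psi$ define
\begin{equation}\label{eq:chi}
 \chi(\psi)=\lim_{T\to\infty}\frac1T\int_0^T\!\!\int\psi\,y_{-t}\dd z\dd t .
\end{equation}
This distribution takes the place of the solution $y-\omega$ of the isotropic neutron transport equation.

\begin{thm}\label{thm:first}
The limits in \eqref{eq:chi} and \eqref{eq:ell} exist, and $\ell:\Ss^1\to\R^2$ is continuous. Let $\eps\to0$ and $\eps k\to x\in\Omega$.

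\noindent{\rm(a)} If $h$ is Lipschitz and $\psi$ is a test function with $\int\psi\dd z=0$, then $\eps^{-1}\langle F^\eps,\psi\rangle_k\to\chi(\psi)\cdot\nabla u(x)$. In particular, if $\zeta(y)$ is a test function with $\sum_l\zeta(y-l)=1$, then
\[
 \eps^{-1}\langle F^\eps,\omega\zeta\rangle_k\to-D\nabla u(x).
\]
{\rm(b)} Let $h=g(x)$ be smooth, and let $\nabla\cdot D\nabla u_1=0$ in $\Omega$ with $u_1=-\ell(n)\cdot\nabla u$ on $\partial\Omega$. Then for every test function $\psi$,
\[
 \langle F^\eps,\psi\rangle_k=(u+\eps u_1)(\eps k)\int\psi\dd z+\eps\,\chi(\psi)\cdot\nabla u(\eps k)+o(\eps).
\]
\end{thm}

\noindent{\it Notation.} We write $\bar y_T=T^{-1}\int_0^Ty_t\dd t$ and $\Delta_T=\bar y_T-y_0$. Since positions depend continuously on the initial state, $\Delta_T$ is continuous on $\cM$. Formula \eqref{eq:ell} reads $\ell(n)=\lim_T\pi_n(\Delta_T)$.

\begin{lem}\label{lem:drift}
There is $\beta\in\R^2$ such that, as $T\to\infty$,
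\[
 \bigl\|\E_k[\bar y_T|\cF_0]-k-\beta\bigr\|_{L^\infty}\to0,\qquad\int\psi\,\bar y_T\dd z\to\chi_0(\psi)+\beta\int\psi\dd z
\]
for every test function $\psi$.
\end{lem}

\begin{proof}
For $s\ge0$ we have
\begin{equation}\label{eq:shift}
 |\bar y_T\circ\Phi_s-\bar y_T|=\frac1T\Bigl|\int_0^s(y_{T+t}-y_t)\dd t\Bigr|\le\frac{Cs}T\Bigl(s+\max_{t\le T}|y_t-y_0|\Bigr).
\end{equation}
Let $w,w'$ agree for $j\ge0$. By (Y2), corresponding collision points in arc $j$ are within $C\theta^j$. The differences of corresponding collision times therefore converge to some $s$. In arc $j$ they are within $\eta_j=C\sum_{i\ge j}\rho_i\theta^i$ of $s$, and $|s|\le\eta_0$. After exchanging the trajectories if necessary, $s\ge0$ and $|y_{t+s}-y'_t|\le C\eta_j$ while $y'_t$ is in arc $j$. Hence $|\bar y_T\circ\Phi_s-\bar y'_T|\le CT^{-1}\sum_j\rho_j\eta_j$. These bounds involve only the common words. With \eqref{eq:shift} and \eqref{eq:max} they give
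\[
 \E_k[\bar y_T|\cF_0]=k+\beta_T+O(T^{-1/2}),\qquad\beta_T=\E_0\bar y_T .
\]

Now apply \eqref{eq:unfold} to $\psi\bar y_T$, and let $m=\lfloor T^{1/4}\rfloor$. By \eqref{eq:shift} we may start the time average at the beginning of arc $m$, with an error $O(T^{-1/4})$. By \eqref{eq:Psi} we may then condition it on $\cF_m$, with an error $O(\theta^m\sqrt T)$. Therefore
\[
 \int\psi\,\bar y_T\dd z=\chi_0(\psi)+\beta_T\int\psi\dd z+o(1).
\]
Take for $\psi$ the function $\zeta$ in Theorem~\ref{thm:first}(a). It has integral $1$, and the left side does not depend on $T$ because $\int_\cM\omega_t\dd z=0$. So $\beta_T$ converges.
\end{proof}

The index $J+1$ need not be a stopping time, and stopping at $N$ lets the walk travel too far from the exit point. We stop instead when the exit has become certain:
\[
 N_*=\min\{j:\PP_k(J<j\,|\,\cF_j)=1\},\qquad\Theta=\sum_{J\le j<N_*}\rho_j .
\]
Almost surely $J<N_*\le N$ and $|S_{N_*}-y_\tau|\le\Theta$.

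\begin{lem}\label{lem:stop}
Uniformly over admissible $G$ and $d(k)\ge b$, all moments of $\Theta$ are bounded, and
\[
 \sup_\xi\bigl|\E_k\bigl[\xi\,\bigl(\Delta_T(Z)-(S_{N_*}-y_\tau)-\beta\bigr)\bigr]\bigr|\to0\qquad\text{as }T\to\infty,
\]
where $\xi$ ranges over $\cF_{N_*}$-measurable variables with $|\xi|\le1$.
\end{lem}

\begin{proof}
Let $t$ be a large integer and $a=C_2\theta^t$ with $C_2$ large. Discard the events in \eqref{eq:jump} and \eqref{eq:graze}, of total probability $Ce^{-ct}$. By (Y2) and Lemma~\ref{lem:graze}(b), changing the words of index greater than $J+t$ does not change $J$. So $N_*\le J+t+1$. Also $d(S_J)\le\rho_J$, whence $d(S_J)\le2t+1$. Induction on $j$ now gives $d(S_j)\le16t^2$ and $\rho_j\le5t$ for $J\le j<N_*$. Thus $\PP_k(\Theta>10t^2)\le Ce^{-ct}$.

Arc $N_*$ begins at a time $t_*\in[\tau,\tau+\Theta]$. By \eqref{eq:shift}, and \eqref{eq:max} for the words after $N_*$, the difference $\bar y_T\circ\Phi_\tau-\bar y_T\circ\Phi_{t_*}$ is $O(T^{-1/2})$ in $L^1$. By Lemma~\ref{lem:drift}, $\E_k[\bar y_T\circ\Phi_{t_*}|\cF_{N_*}]-S_{N_*}$ tends uniformly to $\beta$. Since $\Delta_T(Z)=\bar y_T\circ\Phi_\tau-y_\tau$, the lemma follows.
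\end{proof}

Third moments of $X$ could produce an interior source of order $\eps$. Time reversal excludes this. A related evenness property of the perturbed transfer operator appears in \cite{P}.

\begin{lem}\label{lem:third}
The polynomial $\E(\xi\cdot X)^3$ in $\xi\in\R^2$ is divisible by $\xi\cdot\Sigma\xi$.
\end{lem}

\begin{proof}
For small $\xi$ the equation $\E e^{\xi\cdot X-\lambda R}=1$ defines an analytic function $\lambda(\xi)$ with $\lambda(0)=0$. Let $\kappa_j=\sum_{i<j}\kappa\circ\cT^i$. By (Y1) and the independence of the words, for small $\xi$ and $s$,
\[
 \sum_{j\ge0}e^{-sj}\mu(e^{\xi\cdot\kappa_j})=B_0+B_1\sum_{i\ge0}\bigl(\E e^{\xi\cdot X-sR}\bigr)^i .
\]
Here $B_0$ comes from orbit segments inside one word, and $B_1$ from the first and last words of the other segments. Both are positive and finite, since $\kappa$ is bounded and $R$ has an exponential moment. The series thus converges exactly when $s>\lambda(\xi)$. By time reversal $\kappa_j$ has a symmetric law under $\mu$, so $\lambda$ is even. The terms of order two in the equation for $\lambda$ give $\lambda(\xi)=\xi\cdot\Sigma\xi/(2\E R)+O(|\xi|^4)$. The terms of order three then give $\E(\xi\cdot X)^3=3(\xi\cdot\Sigma\xi)\,\E[R\,\xi\cdot X]/\E R$.
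\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:first}]
Lemma~\ref{lem:drift} and time reversal give $\chi(\psi)=\chi_0(\check\psi)+\beta\int\psi\dd z$. Lemma~\ref{lem:stop} with $\xi=1$ shows that $M_{\Delta_T}(n,s)$ is Cauchy in $T$, uniformly in $n$ and $s$. The limit in Lemma~\ref{lem:cons} extends to continuous $f$, so $\pi_n(\Delta_T)$ is also uniformly Cauchy. Each $\pi_n(\Delta_T)$ is continuous in $n$ by \eqref{eq:holder}. Hence $\ell$ exists and is continuous.

(a) Take $f=\check h$. By Lemma~\ref{lem:grad}, $V(k+l)-V(k)=l\cdot\nabla V(k)+O(\eps^2|l|^2)$. Choose $l$ along a coordinate axis with $|l|=\lfloor\eta/\eps\rfloor$, apply Lemma~\ref{lem:exit}, and then let $\eta\to0$. This gives $\eps^{-1}\nabla V(k)\to\nabla u(x)$, and Lemma~\ref{lem:cell} proves the first claim. The matrix $\Gamma(t)=\int_\cM\omega_0\otimes\omega_t\dd z$ is even in $t$ by time reversal, and hence symmetric by invariance. By \eqref{eq:D},
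\[
 \chi(\omega\zeta)=-\lim_{T\to\infty}\int_0^T\Bigl(1-\frac tT\Bigr)\Gamma(t)\dd t=-D .
\]

(b) Extend $u$ to a smooth compactly supported function on $\R^2$. By Lemma~\ref{lem:third}, $\E u(\eps(l+X))-u(\eps l)$ is $O(\eps^4)$ for $l\in G$. It is $O(\eps^2)$ for all $l$. By Lemma~\ref{lem:occ}, before time $N$ the walk makes on average $O(\eps^{-2})$ steps from $G$ and $O(1)$ steps from outside $G$. Hence $\E_ku(\eps S_{N_*})=u(\eps k)+O(\eps^2)$. Since $\E_k\Theta^2\le C$,
\[
 V(k)=\E_ku(\eps y_\tau)=u(\eps k)-\eps\,\E_k\bigl[\nabla u(\eps S_{N_*})\cdot(S_{N_*}-y_\tau)\bigr]+O(\eps^2).
\]
By Lemma~\ref{lem:stop} we may replace $S_{N_*}-y_\tau$ in the last expectation by $\Delta_T(Z)-\beta$, with an error that vanishes as $T\to\infty$ uniformly in $\eps$. For fixed $T$ we may then replace $\nabla u(\eps S_{N_*})$ by $\nabla u(\eps y_\tau)$ and apply Lemma~\ref{lem:exit}. Letting $T\to\infty$, we find that the expectation tends to
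\[
 \Lambda_x\bigl((\ell(n)-\beta)\cdot\nabla u\bigr)=-u_1(x)-\beta\cdot\nabla u(x).
\]
Thus $V(k)=(u+\eps u_1+\eps\beta\cdot\nabla u)(\eps k)+o(\eps)$. Lemma~\ref{lem:cell}, the convergence of $\eps^{-1}\nabla V$ and the formula for $\chi$ complete the proof.
\end{proof}

\section{Infinite Horizon}\label{sec:inf}

Assume now that the horizon is infinite. A corridor is a maximal open strip that meets no scatterer. Modulo $\Z^2$ there are finitely many, and their directions are rational. For a unit vector $e$ parallel to a corridor, let $\xi_e$ be the primitive lattice vector in its direction, and set
\[
 a_e=\frac{|\xi_e|}{2\pi|Q\cap[0,1]^2|}\sum(\text{width})^2,\qquad A=\sum_ea_e\,e\otimes e .
\]
The first sum runs over the corridors parallel to $e$, modulo $\Z^2$. The second includes both $e$ and $-e$.

If $A$ is invertible, let $\Omega_A=\Omega$. Otherwise all corridors are parallel, and $\Omega_A$ denotes the set of $x\in\Omega$ whose chord in that direction meets $\partial\Omega$ transversally at both ends. This set has full measure by Sard's theorem. For $x\in\Omega_A$, let $\Lambda_x$ now be the exit law from $\Omega$ of Brownian motion with covariance $A$. Put $u(x)=\Lambda_x(\bar h)$, with $\bar h$ given by \eqref{eq:hinf}. Thus $u$ solves $\nabla\cdot A\nabla u=0$ with datum $\bar h$; in the degenerate case it is affine on each chord.

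\begin{thm}\label{thm:inf}
{\rm(a)} If $n\cdot An>0$, $h\in C(\Ss^1)$ and $\psi\in L^1$, the solution of \eqref{eq:half} satisfies
\[
 \lim_{s\to\infty}\int f_{n,s}\,\psi\dd z=\frac2{n\cdot An}\sum_ea_e(e\cdot n)_+^2\,h(-e)\int\psi\dd z .
\]
{\rm(b)} Let $\Omega$ be any bounded smooth domain and $h\in C(\partial\Omega\times\Ss^1)$. If $\eps k\to x\in\Omega_A$, then $\langle F^\eps,\psi\rangle_k\to u(x)\int\psi\dd z$ for every $\psi\in L^1$.

\noindent{\rm(c)} If moreover $h$ is Lipschitz, the current divided by $\eps|\log\eps|$ converges to $-A\nabla u$. That is, for $\phi\in C_c^\infty(\Omega)$,
\[
 \frac{\eps^2}{\eps|\log\eps|}\int\phi(\eps y)\,\omega\,F^\eps(\eps y,\omega)\dd z\to\int_\Omega u\,A\nabla\phi\dd x .
\]
\end{thm}

We use two known facts about long flights.
\begin{itemize}
\item[(L1)] A flight of large length $t$ has direction within $C/t$ of some corridor direction $e$. The set of states in $\cM$ with direction near $e$ that move freely for a time greater than $t$ has measure $(a_e+o(1))/t$. Equivalently, flights near $e$ of length greater than $t$ occur at the mean rate $(a_e+o(1))t^{-2}$ per unit time. See \cite{B,SV2,De}.
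\item[(L2)] There is $\alpha_0\in(0,1)$ such that for every $C_3>0$,
\[
 \mu\bigl(|\kappa|>t,\ |\kappa\circ\cT^i|>|\kappa|^{1-\alpha_0}\text{ for some }0<|i|\le C_3\log|\kappa|\bigr)=O(t^{-2-\alpha_0}).
\]
This is \cite[Lemma 16]{SV2}, summed over the values of $|\kappa|$. Negative $i$ are covered by time reversal.
\end{itemize}

Let $\alpha=\alpha_0/2$. Call a word \emph{$e$-straight} if one of its flights satisfies $|\kappa-\rho e|\le\rho^{1-\alpha}$. The other flights of such a word have total length at most $\rho^{1-\alpha}$.

\begin{lem}\label{lem:straight}
As $t\to\infty$,
\[
 \PP(\rho>t,\ w_0\text{ is not straight})=O(t^{-2-\alpha}),\qquad\PP(\rho>t,\ w_0\text{ is $e$-straight})=(\bar ra_e+o(1))\,t^{-2}.
\]
\end{lem}

\begin{proof}
Choose $C_3$ so that $\E[R;R>\frac12C_3\log t]=O(t^{-4})$, and discard these words. If $\rho>t$, the largest value $L$ of $|\kappa|$ in the word is at least $ct/\log t$, and $R\le C_3\log L$. By (Y1) and (L2), except with probability $C(t/\log t)^{-2-\alpha_0}$ all other flights have $|\kappa|\le L^{1-\alpha_0}$. Then $\rho-L\le CL^{1-\alpha_0}\log L$, and the word is straight by (L1). This proves the first estimate.

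By (Y1) and (L1), the mean number of flights near $e$ of length greater than $t$ in one arc is $(\bar ra_e+o(1))t^{-2}$. In particular $\PP(\rho>t)=O(t^{-2})$. Words that are not straight contribute $O(t^{-2-\alpha}\log t)$ to this mean. The secondary flights of straight words contribute $o(t^{-2})$, since they require $\rho^{1-\alpha}>t$. The main flight of a straight word has length $\rho+O(\rho^{1-\alpha})$, and the second estimate follows.
\end{proof}

The lemma implies
\begin{equation}\label{eq:mom}
 \E[X\otimes X;\rho\le t]=(2\bar rA+o(1))\log t,\qquad\E[\rho;\rho>t]=O(t^{-1}),\qquad\E[\rho^3;\rho\le t]=O(t).
\end{equation}
By truncation and the Lindeberg invariance principle, $\eps(S_j-S_0)$ on the time scale $\eps^{-2}/|\log\eps|$ converges to Brownian motion with covariance $2\bar rA$. On this time scale $\max_j\eps\rho_j\to0$ in probability. For $G=\Omega/\eps$, iteration over time blocks also gives $\PP_k(N>\eps^{-3})\le Ce^{-c/\eps}$.

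\begin{proof}[Proof of Theorem~\ref{thm:inf}]
We prove (a) and (b) together. In case (a), $G=\{y\cdot n<s\}$, the quantity $\delta/\eps$ below is read as $\infty$, and the limit $\eps\to0$ is replaced by that of infinite initial depth.

The \emph{skeleton} of an arc is the polygon through the labels of its successive scatterers. It depends only on $S_j$ and $w_j$, and is at distance less than $b$ from the arc. Let $\hat J$ be the first index for which the skeleton meets $\{d\le b\}$. Then $\{\hat J\ge j\}\in\cF_j$, and the arcs before $\hat J$ lie in $G$. Steps 1 to 3 use only the words $w_j$ with $j\ge0$, so their estimates hold conditionally on $\cF_0$.

In case (b), the invariance principle shows that the law of $\eps S_{\hat J}$ tends to $\Lambda_x$, and that $\max_{j\le\hat J}\eps\rho_j\to0$ in probability. Write $n_l=-\nabla d(l)$. There is $c_0>0$ such that, for small $\delta$ and with probability tending to one,
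\begin{equation}\label{eq:good}
 \rho_j\le\delta/(2\eps)\ \text{ for all }j\le\hat J,\qquad n_{S_j}\cdot An_{S_j}\ge2c_0\ \text{ for all }j\le\hat J\text{ with }d(S_j)\le\delta/\eps .
\end{equation}
The second condition is automatic in case (a) and when $A$ is invertible. Otherwise it holds because $\eps S_j$ stays close to the chord through $x\in\Omega_A$. Fix $\lambda\in(0,1/2)$, and for large $K$ define
\[
 \cZ=\{l\in\Z^2:K\le d(l)\le\delta/\eps,\ n_l\cdot An_l\ge c_0\}.
\]

\step1 Let $l\in\cZ$ and $s=d(l)$. Let $E_e$ be the event that $w_0$ is $e$-straight, that the skeleton stays in $\{d>b\}$ before the main flight, and that this flight ends at a label with $d\le-b$. On $E_e$ the particle leaves $G$ during that flight. We claim that
\begin{equation}\label{eq:one}
\begin{gathered}
 \PP_l(\hat J=0)=\bar rs^{-2}\bigl(\tfrac12n_l\cdot An_l+o(1)\bigr),\qquad\PP_l(E_e)=\bar rs^{-2}\bigl(a_e(e\cdot n_l)_+^2+o(1)\bigr),\\
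 \PP_l\bigl(b<d(S_1)\le\lambda s\bigr)\le(C\lambda+o(1))s^{-2},
\end{gathered}
\end{equation}
where $o(1)\to0$ as $K\to\infty$ and $\delta\to0$, uniformly in $l$ and $\eps$.

All three events require $\rho\ge s/2$. Fix a large $L$. By Lemma~\ref{lem:straight}, the words with $\rho>Ls$ and the words that are not straight contribute at most $(CL^{-2}+o(1))s^{-2}$. On $B(l,Ls)$ we have $d(y)=s-n_l\cdot(y-l)+O(L^2\delta s)$. For the remaining $e$-straight words, each of the first two events therefore occurs if $\rho\,e\cdot n_l>s+o(s)$ and fails if $\rho\,e\cdot n_l<s-o(s)$. The third requires $(1-\lambda)s-o(s)\le\rho\,e\cdot n_l\le s+o(s)$. Lemma~\ref{lem:straight} now gives \eqref{eq:one}, since $L$ is arbitrary.

\step2 We show that for $K$ large and $\delta$ small, depending on $\lambda$,
\begin{equation}\label{eq:deep}
 \limsup_{\eps\to0}\PP_k(S_{\hat J}\notin\cZ)\le C\lambda .
\end{equation}
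Call step $j\le\hat J$ a \emph{skip} if $S_j\in\cZ$ and $b<d(S_{j+1})\le\lambda d(S_j)$. By \eqref{eq:one}, the probability of a skip at step $j$ is at most $C\lambda\,\PP_k(\hat J=j)$. So the probability that any skip occurs is at most $C\lambda$.

Let $s_i=2K(4/\lambda)^i$ for $0\le i\le I$, with $I$ fixed, and let $\nu_i$ be the first time at which $d(S_j)\le s_i/\lambda$. Let $\mathcal E_i$ be the event that $\nu_i\le\hat J$, $d(S_{\nu_i})\ge s_i$ and $n_{S_{\nu_i}}\cdot An_{S_{\nu_i}}\ge2c_0$. Suppose that \eqref{eq:good} holds, that there is no skip, and that $S_{\hat J}\notin\cZ$. Then $d(S_{\hat J})<K$, and for small $\eps$ all the events $\mathcal E_i$ occur.

Condition on $\cF_{\nu_i}$, assume $\mathcal E_i$, and put $s=d(S_{\nu_i})$. By the invariance principle, the walk stays within $s/2$ of $S_{\nu_i}$ for $m=\lfloor c_2s^2/\log s\rfloor$ steps with probability at least $1/2$, if $c_2$ is small. For small $\eps$ all lattice points of this disk lie in $\cZ$. Let $p$ be the probability that time $\hat J$ comes before the walk leaves the disk. Summing the first estimate in \eqref{eq:one} over $m$ steps gives $p\ge cms^{-2}(\frac12-p)$, so $p\ge c/\log s$. That outcome excludes $\mathcal E_{i-1}$, because $s/2>s_{i-1}/\lambda$. Consequently
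\[
 \PP_k\Bigl(\bigcap_{i=0}^I\mathcal E_i\Bigr)\le\prod_{i=1}^I\Bigl(1-\frac c{\log(s_i/\lambda)}\Bigr).
\]
Since $\log s_i$ grows linearly in $i$, the product tends to zero as $I\to\infty$. This proves \eqref{eq:deep}.

\step3 Given $\hat J=j$ and $S_j=l\in\cZ$, the word $w_j$ has the law of $w_0$ under $\PP_l(\,\cdot\,|\hat J=0)$. By \eqref{eq:one}, with conditional probability $2a_e(e\cdot n_l)_+^2/(n_l\cdot An_l)+o(1)$ the exit occurs in arc $j$ with direction $e+o(1)$. These probabilities add up to $1+o(1)$. Let $\eps\to0$, then $K\to\infty$ and $\delta\to0$, and finally $\lambda\to0$. In case (b), \eqref{eq:deep} and the convergence of $\eps S_{\hat J}$ give
\begin{equation}\label{eq:conv}
 \E_k[\check h(\eps y_\tau,\omega_\tau)|\cF_0]\to\Lambda_x(\bar h)=u(x).
\end{equation}
In case (a) the limit is the stated end-state. Lemma~\ref{lem:dens} and time reversal prove (a) and (b).

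\step4 It remains to prove (c). Write $H(z)=\check h(\eps y_\tau,\omega_\tau)$ as a function of the initial state, and $V(k)=\E H(k+z(w))$. Now let $4\delta$ be the distance from $\operatorname{supp}\phi$ to $\partial\Omega$. We first check that
\begin{equation}\label{eq:forget2}
 \E[H(k+z(w))|\cF_0]=V(k)+O(\eps)\qquad\text{if }d(k)\ge\delta/\eps .
\end{equation}
Repeat the proof of \eqref{eq:forget} with $m=\lfloor\eps^{-1/4}\rfloor$, $\eta=C\theta^m$ and $a=\eta^{1/2}$. We have $\PP(\rho_0+\dots+\rho_m\ge\delta/\eps)\le Cm^3\eps^2\le C\eps$. The set $\cB_a$ lies over $C/\eps$ unit squares. By Lemma~\ref{lem:graze}(a), some arc $j<N$ meets it with probability at most $C\eps^{-4}a^{1/2}+Ce^{-c/\eps}$. This replaces \eqref{eq:graze} and proves \eqref{eq:forget2}.

Let $\mathcal I=\eps^2\int\phi(\eps y)\,\omega H\dd z$. By time reversal, the left side in (c) is $-\mathcal I/(\eps|\log\eps|)$. Apply \eqref{eq:unfold}. By \eqref{eq:mom}, the words with $\rho>\delta/\eps$ contribute $O(\eps)$. Along each remaining arc that meets $\eps^{-1}\operatorname{supp}\phi$, the function $H$ is constant. Index the arcs by their final label, and let $y_t$ be the position of $\Phi_tz(w)$. With $\mathbf 1=\mathbf 1_{\{\rho_0\le\delta/\eps\}}$ we get
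\[
 \mathcal I=\frac{\eps^2}{\bar r}\sum_k\E\bigl[\mathbf 1\,H(k+z(\sigma w))\,Y_k\bigr]+O(\eps),\qquad Y_k=\int_0^r\phi(\eps(k-X+y_t))\,\omega_t\dd t,
\]
where $\eps k$ ranges over the $\delta$-neighbourhood of $\operatorname{supp}\phi$. Let $v(w)$ be the position of $z(w)$. Taylor's formula gives
\[
 Y_k=\phi(\eps k)\bigl(X+v(\sigma w)-v(w)\bigr)-\frac\eps2\bigl(X\cdot\nabla\phi(\eps k)\bigr)X+O(\eps\tilde\rho+\eps^2\rho^3),
\]
where $\tilde\rho=\rho^{2-\alpha}$ for straight words and $\tilde\rho=\rho^2$ otherwise. Lemma~\ref{lem:straight} gives $\E\tilde\rho<\infty$, so by \eqref{eq:mom} the remainder contributes $O(\eps)$ to $\mathcal I$.

In the term with $v(w)$, use $H(k+z(\sigma w))=H(k-X+z(w))$ and shift $k$ by $X$. In the term with $v(\sigma w)$, use the invariance of $\PP$. Up to $O(\eps)$, both become $\eps^2\bar r^{-1}\sum_k\phi(\eps k)\E[H(k+z(w))v(w)]$, and they cancel. The other terms of $Y_k$ depend only on $w_0$, which belongs to the past of $\sigma w$. In these terms \eqref{eq:forget2} lets us replace $H(k+z(\sigma w))$ by $V(k)$. Since $\E[\mathbf 1X]=O(\eps)$,
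\[
 \mathcal I=-\frac\eps{2\bar r}\,\E[\mathbf 1\,X\otimes X]\ \eps^2\sum_kV(k)\nabla\phi(\eps k)+O(\eps).
\]
By \eqref{eq:conv} and dominated convergence, the Riemann sum tends to $\int u\nabla\phi\dd x$. The first formula in \eqref{eq:mom} now gives (c).
\end{proof}

\end{document}
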